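\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathscr A}
\newcommand{\W}{\mathscr W}
\newcommand{\Hn}{\mathscr H^n}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title{An Allard theorem for the nonlocal mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study possibly nonsmooth hypersurfaces in $\R^{n+1}$ whose nonlocal mean
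curvature of order $s\in(0,1)$ is $p$-integrable with respect to surface
measure. For $p>n/s$ we show that, below an explicit scale fixed by the energy,
each side of the surface fills a definite fraction of every ball centred on it.
Wherever the enclosed set is also close in measure to a half-space, the surface
is a single $C^{1,s-n/p}$ graph. The H\"older exponent is optimal, and the
estimates require neither convexity nor a bound on the area. At the
scale-invariant exponent $p=n/s$, small energy and closeness to a half-space
give Reifenberg flatness and almost Euclidean area ratios. For smaller $p$ the
results fail.

As applications, surfaces of finite energy with $p>n/s$ are regular outside a
closed null set, and sequences with bounded energy and area subconverge, with
multiplicity one, to such surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $E\subset\R^N$, $N=n+1\ge2$, have smooth boundary $\Sigma$, and fix
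$s\in(0,1)$. The principal value
\begin{equation}\label{H}
H(x):=\lim_{\delta\to0}H_\delta(x),\qquad
H_\delta(x):=\int_{|y-x|>\delta}\frac{1-2\chi_E(y)}{|x-y|^{N+s}}\,dy,
\end{equation}
is the \emph{nonlocal mean curvature} of $\Sigma$ at $x$. It is the first
variation of the fractional perimeter of L.~Caffarelli, J.-M.~Roquejoffre and
O.~Savin \cite{CRS}. Its powers define the \emph{fractional Willmore energies}
\begin{equation}\label{W}
\W_p(E,O):=\int_{\Sigma\cap O}|H|^p\,d\Hn,\qquad \W_p(E):=\W_p(E,\R^N),
\end{equation}
which are scale invariant for $p=n/s$. S.~Blatt, G.~Giacomin, J.~Scheuer and
A.~Schikorra proposed these energies and proved the following
\cite[Theorem~1.1, Corollary~1.2]{BGSS}.

\medskip\noindent
{\it If $p>n/s$ and $E$ is a smooth convex body with $\W_p(E)\le W$, then
around each of its points $\Sigma$ contains a $C^{1,s-n/p}$ graph with size and
norm controlled by $W$. In particular, $\Sigma$ is uniformly lower Ahlfors
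regular at small scales.}

\medskip
Convexity prevents cancellation in the integral that defines $H$. For general
surfaces, \cite{BGSS} treats only a larger energy, with an absolute value inside
that integral. Its authors point out that it is unclear whether $\W_p$ itself
keeps different parts of a surface apart, and they leave the scale-invariant
exponent aside.

For the classical mean curvature, the corresponding theory is Allard's
\cite{All}. In the nonlocal setting, flatness is known to imply regularity for
minimizers \cite{CRS}, for almost minimizers \cite{CG,FFMMM,DSVV}, for viscosity
solutions with bounded curvature \cite{Moy}, and, very recently, for stationary
sets \cite{Stat}. Area density bounds for $H=0$ are proved in \cite{Th}.
Curvature prescribed by a Sobolev function on the ambient space is studied in
\cite{MSW}, and Lipschitz graphs of prescribed curvature in \cite{Fall}. None of
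these works covers an $L^p$ bound with respect to $\Hn$. This leaves the
question:

\begin{quote}
{\it Does an $L^p$ bound on the nonlocal mean curvature control a general
hypersurface, in the way that Allard's theorem does for the classical one?}
\end{quote}

The usual route is obstructed. The nonlocal monotonicity formula controls the
fractional perimeter, whereas its error term involves $\int|H|\,d\Hn$, and hence
the area, which is a stronger quantity. Nor is there a general fractional
Michael--Simon inequality to fall back on \cite{JP}.

We use instead an idea from the work of P.~Strzelecki and H.~von der Mosel on
integral Menger curvature \cite{SvdM}. They enlarge a region free of the surface
until it first hits the surface. They also observe that segments joining the two
sides must cross the surface, which therefore has large projections. This gives
them uniform Ahlfors regularity, and then regularity, with no monotonicity
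formula. In our problem the \emph{first hits} of parallel segments have two
further virtues. They project injectively, so $H$ can be integrated over them
without knowing the area. And all the hidden sheets behind them contribute to
$H$ with one sign. We estimate the curvature only at such points.

The results hold for the class $\A(\Omega)$ of Definition~\ref{def:adm}, in
which the limit \eqref{H} is only required to exist in the mean. This class
contains all sets with $C^2$ boundary in $\Omega$, and many with edges, conical
points or self-intersections. We write
\begin{equation}\label{Lambda}
\Lambda(x,r):=r^{s-n/p}\,\W_p(E,B(x,r))^{1/p}
\end{equation}
for the scale-invariant local energy.

\begin{theorem}[Uniform density bounds]\label{thm:density}
There are $\eps_0,\sigma>0$, depending only on $n$ and $s$, with the following
property. If $p\ge n/s$, $E\in\A(B(x,r))$, $x\in\Sigma$ and
$\Lambda(x,r)\le\eps_0$, then
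\begin{equation}\label{density}
|B(x,r)\cap E|\ge\sigma r^N,\qquad |B(x,r)\setminus E|\ge\sigma r^N,\qquad
\Hn(\Sigma\cap B(x,r))\ge\sigma r^n.
\end{equation}
In particular, if $p>n/s$, $E\in\A(\R^N)$ and $\W_p(E)\le W$, then
\eqref{density} holds for all $x\in\Sigma$ and all
$r\le R_0:=(\eps_0^p/W)^{1/(sp-n)}$.
\end{theorem}

So isolated thin sheets, slits and tentacles are excluded below the scale $R_0$.
The proof is in Sections~\ref{sec:3} and~\ref{sec:4}. In our main result,
$B_1$ is the unit ball of $\R^N$, $D_r$ is the disc of radius $r$ in $\R^n$, and
$Z_r=D_r\times(-r,r)$.

\begin{theorem}[Nonlocal Allard theorem]\label{thm:allard}
Let $p>n/s$ and $\alpha=s-n/p$. There are $\eps_*,C>0$, depending only on
$n,s,p$, such that the following holds. If $0<\eps\le\eps_*$ and $E\in\A(B_1)$
satisfies
\begin{equation}\label{small}
\W_p(E,B_1)\le\eps^p,\qquad |(E\triangle\{x_N<0\})\cap B_1|\le\eps,
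\end{equation}
then in $Z_{1/2}$ the surface $\Sigma$ is the graph, and $E$ the subgraph, of a
function $u$ with
\[
\|u\|_{C^{1,\alpha}(D_{1/2})}\le C\eps^{\frac{n}{p(N+s)}}.
\]
\end{theorem}

Unlike Allard's theorem, this has no hypothesis on area or multiplicity. The
classical analogue is false, as three nearby parallel planes show. The theorem
contains the convex result quoted above (Remark~\ref{rem:convex}). To prove it,
we show in Section~\ref{sec:5} that the first hits from above and from below are
a sub- and a supersolution of one equation. The error terms in these two
inequalities force the two functions together, and what remains is essentially a
linear equation. Section~\ref{sec:6} iterates the resulting gain in flatness.

\begin{corollary}[Regularity almost everywhere]\label{cor:ae}
If $p>n/s$, $E\in\A(\Omega)$ and $\W_p(E,\Omega)<\infty$, then $\Sigma$ is an
embedded $C^{1,s-n/p}$ hypersurface outside a relatively closed set of
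$\Hn$-measure zero.
\end{corollary}

By contrast, an integral varifold with bounded classical mean curvature can have
a singular set of positive measure \cite[6.1]{Bra}. At the scale-invariant
exponent we obtain the following.

\begin{theorem}[The scale-invariant case]\label{thm:critical}
Let $p=n/s$. For each $\vartheta>0$ there are $\eps,r_0>0$, depending only on
$n,s,\vartheta$, such that if $E\in\A(B_1)$ satisfies \eqref{small}, then for
all $x\in\Sigma\cap B_{1/2}$ and $\varrho\le r_0$ there is a hyperplane $P$ with
these properties:
\begin{enumerate}
\item[\rm(i)] $\Sigma\cap B(x,\varrho)$ lies within $\vartheta\varrho$ of $P$,
and $P\cap B(x,\varrho)$ lies within $\vartheta\varrho$ of $\Sigma$;
\item[\rm(ii)] some $\vartheta$-Lipschitz graph $\Gamma$ over $P$ satisfies
$\Hn(\Sigma\cap B(x,\varrho)\setminus\Gamma)\le\vartheta\varrho^n$;
\item[\rm(iii)] $\big|\Hn(\Sigma\cap B(x,\varrho))-|D_\varrho|\big|
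\le\vartheta\varrho^n$.
\end{enumerate}
\end{theorem}

For small $\vartheta$, property (i) is the hypothesis of Reifenberg's
topological disc theorem \cite{Rei}. The last section concerns sequences.

\begin{theorem}[Compactness]\label{thm:compact}
Let $p>n/s$. Let $E_j\in\A(\R^N)$ be bounded sets with connected boundaries
$\Sigma_j\ni0$, such that $\W_p(E_j)\le W$ and $\Hn(\Sigma_j)\le A$. Along a
subsequence, $E_j\to E$ in measure and $\Sigma_j\to\Sigma=\partial E$ in
Hausdorff distance. There is a closed set $S\subset\Sigma$ with $\Hn(S)=0$ such
that $\Sigma\setminus S$ is a $C^{1,s-n/p}$ hypersurface, and near each of its
points the $\Sigma_j$ are eventually single graphs converging in $C^1$.
Moreover, $\Sigma\setminus S$ has a nonlocal mean curvature $H$ in the weak
sense \eqref{weakH}, and
\[
\int_{\Sigma\setminus S}|H|^p\,d\Hn\le\liminf_{j\to\infty}\W_p(E_j),\qquad
\Hn(\Sigma)\le\liminf_{j\to\infty}\Hn(\Sigma_j).
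\]
\end{theorem}

This applies to a minimizing sequence for $\W_p$ in any class of smooth closed
connected surfaces of bounded area. It produces a limit which is regular almost
everywhere and whose energy does not exceed the infimum. We do not claim that the
topological type survives on $S$.

\begin{remark}
Appendix~\ref{app} shows that the range of $p$ and the H\"older exponent are
optimal, and that the flatness hypothesis in \eqref{small} is needed. We do not
treat sets whose curvature is given only as a distribution, so our results
complement those of \cite{Stat}. We do not track the constants as $s\to1$.
\end{remark}

\begin{remark}
Besides \cite{SvdM}, we borrow several ideas. Upper and lower height functions
were used for varifolds by R.~Sch\"atzle \cite{Sch}. The weak form of the
equation for nonlocal graphs is as in \cite{CL}. The level set iteration and the
harmonic approximation go back to De Giorgi, and carrying the tails through the
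iteration to \cite{CRS}. The decomposition behind
Theorem~\ref{thm:critical}(ii) is of the type introduced by S.~Semmes
\cite{Sem}.
\end{remark}

\section{Notation and admissible surfaces}

\subsection{Conventions}

\textbf{Points and balls.} Balls $B(x,r)$ are open, and $B_r=B(0,r)$. We write
$x=(\xi,t)$ and $y=(\zeta,\tau)$ with $\xi,\zeta\in\R^n$, and always
$d=|\xi-\zeta|$. We set $K(z)=|z|^{-N-s}$. Unless stated otherwise, $c$ and $C$
are positive constants depending only on $n$ and $s$.

\smallskip\noindent
\textbf{Sets of finite perimeter.} We use these standard facts
\cite[Chapter~3]{AFP}. An open set whose boundary has locally finite
$\Hn$-measure has locally finite perimeter, bounded by that measure. For a set
of locally finite perimeter, the reduced boundary $\partial^*E$ contains
$\Hn$-almost every point at which the density of $E$ is neither $0$ nor $1$. At
each point of $\partial^*E$, the blow-ups of $E$ converge locally in measure to a
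half-space.

\subsection{The admissible class}

\begin{definition}\label{def:adm}
Let $\Omega\subset\R^N$ be open, $E\subset\R^N$ measurable, and
$\Sigma=\partial E\cap\Omega$. We write $E\in\A(\Omega)$ if
\begin{enumerate}
\item[(i)] $E\cap\Omega$ is open, and each point of $\Sigma$ is a limit of
points of $\Omega\setminus\overline E$;
\item[(ii)] $\Hn(\Sigma\cap Q)<\infty$ for each compact $Q\subset\Omega$;
\item[(iii)] as $\delta\to0$, the functions $H_\delta$ converge in
$L^1(\Sigma\cap Q,\Hn)$ for each such $Q$.
\end{enumerate}
The limit in (iii) is denoted by $H$.
\end{definition}

The measure in (ii) never enters the constants. The class is invariant under
similarities. If $E$ is admissible, so is $\R^N\setminus(E\cup\Sigma)$, with the
same surface and with curvature $-H$.

\begin{example}[Smooth surfaces]
A half-space has $H_\delta=0$ on its boundary. Comparison with the tangent
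half-space gives $|H_\delta-H|\le C_\Sigma\,\delta^{\lambda-s}$ locally on a
$C^{1,\lambda}$ boundary with $\lambda>s$. Such boundaries are admissible.
\end{example}

\begin{example}[Singular surfaces]\label{ex:sing}
Assume (i) and (ii). Suppose that almost every $x\in\Sigma$ is touched by two
balls of radius $\varrho(x)$, one in $E$ and one outside $E$. The same comparison
shows that $H_\delta(x)$ converges and that $|H_\delta(x)|\le C\varrho(x)^{-s}$.
Thus (iii) holds if $\varrho^{-s}$ is locally integrable on $\Sigma$. As $s<1$,
this covers polyhedra, cones over smooth hypersurfaces of the sphere, and the
cross $\{x_1x_2>0\}$.
\end{example}

\subsection{Two estimates along vertical lines}

The first estimate replaces all information on the area.

\begin{lemma}\label{lem:graph}
Let $E\in\A(\Omega)$. Let $f$ be a Borel function on a Borel set
$S\subset\R^n$, whose graph lies in $\Sigma\cap Q$ for a compact
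$Q\subset\Omega$. Then $H_\delta(\cdot,f(\cdot))\to H(\cdot,f(\cdot))$ in
$L^1(S)$, and
\[
\int_S|H(\xi,f(\xi))|\,d\xi\le\W_p(E,Q)^{1/p}\,|S|^{1-1/p}.
\]
\end{lemma}

\begin{proof}
The projection onto $\R^n$ does not increase $\Hn$. Hence
$\int_Sv(\xi,f(\xi))\,d\xi\le\int_{\Sigma\cap Q}v\,d\Hn$ for Borel functions
$v\ge0$. Take $v=|H_\delta-H|$, and then $v=|H|^p$ together with H\"older's
inequality.
\end{proof}

For $d>0$ put
\[
k_d(h):=(d^2+h^2)^{-(N+s)/2},\qquad G_d(m):=2\int_0^mk_d(h)\,dh .
\]
Define $k_d^\delta$ and $G_d^\delta$ in the same way, with the kernel set to zero
where $d^2+h^2\le\delta^2$. Since $k_d^\delta$ is even, for all $t,t'\in\R$,
\begin{equation}\label{line}
\int_\R\big(1-2\chi_{(-\infty,t')}(\tau)\big)k^\delta_d(t-\tau)\,d\tau
=G^\delta_d(t-t').
\end{equation}
The function $G_d^\delta$ is odd, nondecreasing, Lipschitz with constant
$2d^{-N-s}$, and bounded by $C\max\{d,\delta\}^{-n-s}$. Its increments increase
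to those of $G_d$ as $\delta\downarrow0$. By scaling,
\begin{equation}\label{Gsize}
c\min\{|m|,d\}\le d^{N+s}|G_d(m)|\le C\min\{|m|,d\}.
\end{equation}
Since $0\le k_d(0)-k_d(h)\le Cd^{-N-s}\min\{|h|/d,1\}$, we also have
\begin{equation}\label{Glin}
|G_d(m)-2m\,d^{-N-s}|\le Cd^{-1}\,m\,G_d(m).
\end{equation}

For a bounded Borel function $f$ with compact support in $\R^n$ and
$\phi\in C_c^\infty(\R^n)$, write $m=f(\xi)-f(\zeta)$ and
\begin{gather*}
\langle f,\phi\rangle:=\frac12\iint G_d(m)\big(\phi(\xi)-\phi(\zeta)\big)\,
d\zeta\,d\xi,\qquad
\X(f,\rho):=\int_{D_\rho}\int_{\R^n}m\,G_d(m)\,d\zeta\,d\xi,\\
L\phi(\xi):=2\,\mathrm{p.v.}\!\int\frac{\phi(\xi)-\phi(\zeta)}{d^{N+s}}\,d\zeta .
\end{gather*}
The \emph{excess} $\X$ has a nonnegative integrand. The operator $L$ is a
positive multiple of $(-\Delta)^{(1+s)/2}$ on $\R^n$, and
$\|L\phi\|_\infty\le C\|\phi\|_{C^2}$.

\begin{lemma}\label{lem:lin}
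If $\phi\in C_c^\infty(D_\rho)$ and $\rho\le16$, then
\[
|\langle f,\phi\rangle|\le C\|\nabla\phi\|_\infty,\qquad
\Big|\langle f,\phi\rangle-\int fL\phi\Big|\le C\|\nabla\phi\|_\infty\,\X(f,\rho).
\]
\end{lemma}

\begin{proof}
The first bound, and absolute convergence, follow from $|G_d|\le Cd^{-n-s}$. For
the second, restrict the double integral to $d>\delta$ and replace $G_d(m)$ by
$2md^{-N-s}$. By \eqref{Glin} and symmetry, the error is at most
$C\|\nabla\phi\|_\infty\X(f,\rho)$. The new integral equals
$2\int f(\xi)\int_{d>\delta}(\phi(\xi)-\phi(\zeta))d^{-N-s}\,d\zeta\,d\xi$, which
tends to $\int fL\phi$.
\end{proof}

\section{From curvature bounds to uniform density}\label{sec:3}

Theorem~\ref{thm:density} rests on the following statement about the point where
a growing ball first meets the surface. We prove it in the next section.

\begin{proposition}[Volume near a first hit]\label{prop:hit}
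There are $\eps_0,\sigma_0>0$, depending only on $n$ and $s$, with the following
property. Let $p\ge n/s$, $E\in\A(B_3)$, $0\in\Sigma$, $E\cap B(e_N,1)=\emptyset$
and $\W_p(E,B_3)\le\eps_0^p$. Then $|E\cap B_3|>\sigma_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Normalize to $x=0$ and $r=1$, and suppose that $|E\cap B_1|\le\sigma$. By the
weak $L^1$ bound for the maximal function, there is $C_0=C_0(n)$ such that
\begin{equation}\label{max}
|E\cap B_1\cap B(z,\varrho)|\le C_0\sigma\varrho^N\qquad\text{for all }\varrho>0
\end{equation}
holds for all $z$ outside a set of measure $\frac12|B_{1/10}|$. Since
$|\Sigma|=0$, for small $\sigma$ we can choose such a point $z$ in
$B_{1/10}\setminus\overline E$.

Enlarge the ball about $z$ until it first hits $\Sigma$, at a point $x_0$. Its
radius is then $\varrho=\dist(z,\Sigma)<1/10$, it is disjoint from $E$, and
$B(x_0,3\varrho)\subset B(z,4\varrho)\subset B_1$. Apply a similarity taking
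$x_0$ to $0$ and $z$ to $e_N$. It multiplies the energy by
$\varrho^{sp-n}\le1$. Proposition~\ref{prop:hit} and \eqref{max} now give
$\sigma_0<4^NC_0\sigma$, which is false for small $\sigma$.

The same argument applies to the complement. After decreasing $\sigma$, the area
bound follows from the relative isoperimetric inequality in $B_1$.
\end{proof}

\begin{corollary}\label{cor:diam}
If $p>n/s$, $E\in\A(\R^N)$, $\W_p(E)\le W$ and $\Sigma$ is connected, then
$\diam\Sigma\le CR_0^{1-n}\Hn(\Sigma)$.
\end{corollary}

\begin{proof}
By \eqref{density}, a maximal $R_0$-separated subset of $\Sigma$ has at most
$2^n\sigma^{-1}R_0^{-n}\Hn(\Sigma)$ points. The balls of radius $R_0$ about these
points cover the connected set $\Sigma$.
\end{proof}

\section{First hits: proof of Proposition~\ref{prop:hit}}\label{sec:4}

Here is the idea. We drop vertical segments from the empty ball and record where
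they first meet $E$. If $E$ has little volume, the curvature at the highest of
these points is positive on average. A small energy then makes the superlevel
sets of the height function shrink so quickly that they vanish before reaching
the point of contact.

Suppose that $|E\cap B_3|\le\sigma_0$. The constants $\sigma_0$ and $\eps_0$ are
fixed below.

\medskip\noindent\textbf{Step 1 (the height function).}
For $\xi\in D_{1/2}$ let
\[
f(\xi):=\sup\big(\{t\in(-1,\tfrac12]:(\xi,t)\in E\}\cup\{-1\}\big).
\]
The ball $B(e_N,1)$ contains $\{|\xi|^2<t\le\frac12\}$, so $f(\xi)\le|\xi|^2$.
As $E\cap B_3$ is open, $f$ is lower semicontinuous, and
$(\xi,f(\xi))\in\Sigma$ whenever $f(\xi)>-1$. Put
\[
\varphi(\xi):=2|\xi|^2,\qquad w:=f-\varphi,\qquad S_\lambda:=\{w>-\lambda\}
\quad\text{for }0<\lambda\le\lambda_0:=\tfrac1{100}.
\]
Since $w\le-|\xi|^2$, we have $S_\lambda\subset D_{1/10}$ and
$|f|\le\frac1{100}$ on $S_\lambda$. Each $S_\lambda$ is open. It is nonempty,
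because $E$ has points arbitrarily close to $0$. Thus
\begin{equation}\label{Spos}
|S_\lambda|>0\qquad\text{for all }\lambda\in(0,\lambda_0].
\end{equation}

\noindent\textbf{Step 2 (curvature at a first hit).}
Let $\xi\in S_{\lambda_0}$, $x=(\xi,f(\xi))$ and $0<\delta<\kappa\le\frac1{10}$.
We split the integral $H_\delta(x)$ along the cylinder $\{d<\kappa\}$.

Outside the cylinder, the integral of $K(x-y)$ is $c_1\kappa^{-s}$ for some
$c_1>0$. Its integral over the part of $E$ outside the cylinder is at most
$\sigma_0\kappa^{-N-s}+C$. Inside the cylinder,
\[
\chi_E(\zeta,\tau)\le\chi_{(-\infty,f(\zeta)]}(\tau)+\chi_{(1/2,\infty)}(\tau),
\]
and the last term contributes at most $C$. By \eqref{line},
\[
H_\delta(x)\ge\int_{d<\kappa}G_d^\delta\big(f(\xi)-f(\zeta)\big)\,d\zeta
+c_1\kappa^{-s}-2\sigma_0\kappa^{-N-s}-C .
\]
Next, $\varphi(\xi)-\varphi(\zeta)=4\xi\cdot(\xi-\zeta)-2d^2$. Since $G_d^\delta$
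is odd and Lipschitz with constant $2d^{-N-s}$,
\[
\Big|\int_{d<\kappa}G_d^\delta\big(\varphi(\xi)-\varphi(\zeta)\big)\,d\zeta\Big|
\le4\int_{d<\kappa}d^{1-n-s}\,d\zeta\le C .
\]
The constants do not depend on $\kappa$ or $\delta$. We fix $\kappa$ so small
that $c_1\kappa^{-s}$ exceeds their sum by $2$, and we set
$\sigma_0:=\kappa^{N+s}/2$. Then
\begin{equation}\label{Hlower}
H_\delta(x)\ge1+\int_{d<\kappa}J_\delta(\xi,\zeta)\,d\zeta,\qquad
J_\delta:=G_d^\delta\big(f(\xi)-f(\zeta)\big)
-G_d^\delta\big(\varphi(\xi)-\varphi(\zeta)\big).
\end{equation}

\noindent\textbf{Step 3 (integration over a superlevel set).}
The function $J_\delta$ is bounded and antisymmetric, and $J_\delta\ge0$ where
$w(\xi)\ge w(\zeta)$. Integrate \eqref{Hlower} over $S_\lambda$. The pairs in
$S_\lambda\times S_\lambda$ cancel, and on the remaining pairs $J_\delta$
increases to the function $J$ defined with $G_d$. Let $\delta\to0$ and use
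Lemma~\ref{lem:graph}. Since $|S_\lambda|\le1$ and $1/p\le s/n$, we obtain
\begin{equation}\label{level}
|S_\lambda|+\iint_{\xi\in S_\lambda,\ \zeta\notin S_\lambda,\ d<\kappa}J
\le\eps_0|S_\lambda|^{1-s/n}.
\end{equation}

\noindent\textbf{Step 4 (the iteration).}
Define $\varrho(\lambda)$ by $|D_{\varrho(\lambda)}|=|S_\lambda|$. By
\eqref{level}, $|S_\lambda|\le\eps_0^{n/s}$. So for small $\eps_0$ we have
$\varrho(\lambda)\le\min\{\kappa/2,\lambda_0/4\}$.

Let $\lambda\in[\lambda_0/2,\lambda_0]$ and $\varrho=\varrho(\lambda)$. Consider
$\xi\in S_{\lambda-\varrho}$ and $\zeta\notin S_\lambda$ with $d<2\varrho$. Then
$m_0:=\varphi(\xi)-\varphi(\zeta)$ satisfies $|m_0|\le2\varrho$, and
$f(\xi)-f(\zeta)\ge m_0+\varrho$. Hence
\[
J\ge2\int_{m_0}^{m_0+\varrho}k_d(h)\,dh\ge c\varrho^{-n-s}.
\]
For each $\xi$, these $\zeta$ fill a set of measure at least
$(2^n-1)|D_\varrho|$. Thus \eqref{level} gives
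$c\varrho^{-s}|S_{\lambda-\varrho}|\le\eps_0|S_\lambda|^{1-s/n}$, that is,
\[
|S_{\lambda-\varrho(\lambda)}|\le C\eps_0|S_\lambda|\le2^{-n}|S_\lambda|
\]
for small $\eps_0$. Set $\lambda_{j+1}:=\lambda_j-\varrho(\lambda_j)$. By
induction, $\varrho(\lambda_j)\le2^{-j}\lambda_0/4$ and
$\lambda_j\ge\lambda_0/2$ for all $j$. Therefore $|S_{\lambda_0/2}|=0$, which
contradicts \eqref{Spos}. \hfill$\Box$

\section{Large projections and decay of flatness}\label{sec:5}

For a half-space $\Pi$ with outer unit normal $\nu_\Pi$, we measure flatness by
the scale-invariant quantity
\[
\beta(x,r,\Pi):=r^s\int_{E\triangle\Pi}\frac{dy}{(r+|y-x|)^{N+s}} .
\]
Directly from the definition, for $|x'-x|\le r$, $0<\theta\le1$ and $R>0$,
\begin{equation}\label{beta}
\begin{gathered}
\beta(x',r,\Pi)\le2^{N+s}\beta(x,r,\Pi),\qquad
\beta(x,\theta r,\Pi)\le\theta^{-N}\beta(x,r,\Pi),\\
|(E\triangle\Pi)\cap B(x,Rr)|\le(1+R)^{N+s}r^N\beta(x,r,\Pi).
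\end{gathered}
\end{equation}
This section proves the following result, where $\gamma:=(1-s)/N$.

\begin{proposition}[Gain in flatness]\label{prop:decay}
There are $b_0\in(0,1)$ and $C_1\ge1$, depending only on $n$ and $s$, with the
following property. Let $p\ge n/s$, $E\in\A(B(x_0,50))$ and $x_0\in\Sigma$.
Suppose that
\[
\Lambda:=\Lambda(x_0,50)\le\eps_0,\qquad\beta(x_0,1,\Pi)\le b,\qquad0<b\le b_0 .
\]
Then there is a half-space $\Pi'$ with $|\nu_{\Pi'}-\nu_\Pi|\le C_1b$ and
\[
\beta(x_0,\theta,\Pi')\le C_1\theta^sb+C_1\theta^{-N}\big(b^{1+\gamma}+\Lambda\big)
\qquad\text{for all }\theta\in(0,1].
\]
\end{proposition}

We assume these hypotheses for the rest of the section. We choose coordinates in
which $\Pi=\{t<0\}$ and $x_0=(0,t_0)$, and we abbreviate
\[
U:=E\triangle\Pi,\qquad\omega:=b^{1+\gamma}+\Lambda .
\]

\subsection{The two height functions}

\begin{lemma}[Large projections]\label{lem:proj}
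If $b_0$ is small, then for some $\eta=C_2b^{1/N}\le\frac1{100}$, with
$C_2=C_2(n,s)$, the following holds.
\begin{enumerate}
\item[\rm(i)] We have $|t_0|\le\eta$ and $\Sigma\cap Z_{32}\subset\{|t|\le\eta\}$.
The part of $Z_{32}$ above this slab misses $E$, and the part below lies in $E$.
Hence every segment $\{\xi\}\times[-\eta,\eta]$ with $\xi\in D_{32}$ meets
$\Sigma$.
\item[\rm(ii)] Let $f^+(\xi)$ and $f^-(\xi)$ be the largest and the smallest
height at which this segment meets $\Sigma$, and let
$\ell:=\max\{|f^+|,|f^-|\}$. Then $\int_{D_{32}}\ell\le Cb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\Sigma\cap B(x_0,49)$ and $r\le1$. If $B(x,r)$ misses $\partial\Pi$,
Theorem~\ref{thm:density} and \eqref{beta} give
\begin{equation}\label{off}
\sigma r^N\le|U\cap B(x,r)|\le|U\cap B(x_0,50)|\le Cb .
\end{equation}
With $x=x_0$ and $r=\min\{|t_0|,1\}$ this shows $|t_0|<1$. For
$x=(\xi,t)\in\Sigma\cap Z_{32}$ and $r=\min\{|t|/2,1\}$ it shows
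$|t|\le C_2b^{1/N}$. The two parts of $Z_{32}$ outside the slab are connected and
miss $\Sigma$, so each lies in $E$ or misses $E$. As $|U\cap Z_{32}|\le Cb$ is
small, (i) follows.

The functions $f^\pm$ are semicontinuous. Suppose $\ell=\ell(\xi)>0$, and apply
\eqref{off} with $r=\ell/2$ at a point $(\xi,\pm\ell)\in\Sigma$. Every point
$(\zeta,\tau)$ of that ball satisfies $d<|\tau|<2\ell$. Hence
\[
\ell(\xi)\le C\int_{U\cap B(x_0,50)}|\tau|^{-n}\chi_{\{d<|\tau|\}}\,d\zeta\,d\tau .
\]
Integration in $\xi$ gives (ii).
\end{proof}

We now localize. This will be done twice, with $R=16$ and with $R=1$. For either
value, let
\[
F:=(E\cap Z_{2R})\cup(\Pi\setminus Z_{2R}),
\]
and redefine $f^\pm$ and $\ell$ to be zero outside $D_{2R}$. Each vertical slice
$F_\zeta\subset\R$ satisfies
\[
(-\infty,f^-(\zeta))\subset F_\zeta\subset(-\infty,f^+(\zeta)] .
\]
For $x\in Z_R$ and $\delta<1$, the integral \eqref{H} formed with $F$ equals
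$H_\delta(x)+g(x)$, where
\[
g(x):=2\int(\chi_E-\chi_F)(y)\,K(x-y)\,dy .
\]
Since $E\triangle F=U\setminus Z_{2R}$, we have $\|g\|_{C^2(Z_R)}\le Cb$. Put
$g_0(\xi):=g(\xi,0)$ and $h^\pm_\delta(\xi):=(H_\delta+g)(\xi,f^\pm(\xi))$. By
Lemma~\ref{lem:graph} and Lemma~\ref{lem:proj}(ii), $h_\delta^\pm\to h^\pm$ in
$L^1(D_R)$, and
\begin{equation}\label{hg}
\|h^\pm-g_0\|_{L^1(D_R)}\le C(\Lambda+b^2)\le C\omega .
\end{equation}

Write $I_\zeta:=(f^-(\zeta),f^+(\zeta))$. By \eqref{line}, for $\xi\in D_R$,
\begin{equation}\label{pointwise}
\int_{\R^n}G_d^\delta\big(f^\pm(\xi)-f^\pm(\zeta)\big)\,d\zeta
\pm a^\pm_\delta(\xi)=h^\pm_\delta(\xi),
\end{equation}
where
\[
a^+_\delta(\xi):=2\int_{\R^n}\int_{I_\zeta\setminus F_\zeta}
k_d^\delta(f^+(\xi)-\tau)\,d\tau\,d\zeta,\qquad
a^-_\delta(\xi):=2\int_{\R^n}\int_{I_\zeta\cap F_\zeta}
k_d^\delta(f^-(\xi)-\tau)\,d\tau\,d\zeta .
\]
These two terms contain all the hidden sheets. They are nonnegative and increase
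to limits $a^\pm$ as $\delta\downarrow0$. Multiply \eqref{pointwise} by
$\phi\in C_c^\infty(D_R)$, symmetrize, and let $\delta\to0$. Taking $\phi\ge0$
first, we see that $a^\pm$ are locally integrable in $D_R$. Then for all such
$\phi$,
\begin{equation}\label{weak}
\langle f^\pm,\phi\rangle\pm\int a^\pm\phi=\int h^\pm\phi .
\end{equation}

\subsection{The excess and the gap}

\begin{lemma}\label{lem:excess}
For $R\in\{1,16\}$ we have $\X(f^\pm,R/2)\le C\omega$.
\end{lemma}

\begin{proof}
Write $f=f^\pm$. Let $R/2\le\rho<\rho'\le R$ with $\rho'-\rho=R/(2N+2)$. Choose
$\phi\in C_c^\infty(D_{\rho'})$ with $0\le\phi\le1$, $\phi=1$ on $D_\rho$, and
$\|\phi\|_{C^2}\le C$.

Multiply \eqref{pointwise} by $\psi:=\phi\cdot(f\pm\eta)$ and integrate. The term
$\pm\int a_\delta^\pm\psi$ is nonnegative, and we drop it. We symmetrize the
double integral and use
\[
\psi(\xi)-\psi(\zeta)=\frac{\phi(\xi)+\phi(\zeta)}2\,m
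+\big(\phi(\xi)-\phi(\zeta)\big)\Big(\frac{f(\xi)+f(\zeta)}2\pm\eta\Big).
\]
As $\delta\to0$, monotone convergence applies to the first summand and dominated
convergence to the second. We obtain
\[
\tfrac12\X(f,\rho)\le2\eta\|h^\pm\|_{L^1(D_R)}+\eta|\langle f,\phi\rangle|
+C\iint\ell(\xi)\,d\,|G_d(m)|\,d\zeta\,d\xi .
\]
The first term is at most $C\eta(b+\omega)$, by \eqref{hg}. By
Lemma~\ref{lem:lin} and $\|f\|_{L^1}\le Cb$, the second is at most
$C\eta\min\{1,b+\X(f,\rho')\}$. In the third, $|m|\le2\eta$, so \eqref{Gsize}
gives
\[
\int d\,|G_d(m)|\,d\zeta\le C\int\min\{\eta,d\}\,d^{-n-s}\,d\zeta\le C\eta^{1-s}.
\]
This term is therefore at most $C\eta^{1-s}b\le Cb^{1+\gamma}$. Altogether,
\[
\X(f,\rho)\le C\omega+C\eta\min\{1,\X(f,\rho')\}.
\]
We apply this $N+1$ times, starting from $\rho'=R$, and get
$\X(f,R/2)\le C\omega+C\eta^{N+1}$. Finally,
$\eta^{N+1}=C_2^N\eta b\le C\omega$.
\end{proof}

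The next lemma takes the place of a multiplicity hypothesis.

\begin{lemma}[The gap is of higher order]\label{lem:gap}
We have
\begin{equation}\label{gap}
\int_{D_2}(f^+-f^-)\le C\omega .
\end{equation}
Moreover, for $R=1$ and all $\phi\in C_c^\infty(D_{1/4})$,
\begin{equation}\label{almost}
\Big|\int f^+L\phi-\int g_0\phi\Big|\le C\omega\|\nabla\phi\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Fix a nonnegative $\phi\in C_c^\infty(D_{R/2})$ which equals $1$ on $D_{R/4}$,
and subtract the two equations \eqref{weak}. By \eqref{hg} and
Lemmas~\ref{lem:lin} and~\ref{lem:excess},
\begin{equation}\label{aa}
\int_{D_{R/4}}(a^++a^-)\le C\omega+C\int_{D_{2R}}(f^+-f^-).
\end{equation}

First take $R=16$. By Lemma~\ref{lem:proj}(ii), the right side is at most
$C(b+\Lambda)$. Let $\zeta\in D_2$, $d<\eta$ and $\tau\in I_\zeta$. Then
$\xi\in D_4$, and $k_d(f^\pm(\xi)-\tau)\ge(3\eta)^{-N-s}$ for both signs. Each
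such $\tau$ is counted either in $a^+(\xi)$ or in $a^-(\xi)$. Hence
\[
c\,\eta^{-1-s}\int_{D_2}(f^+-f^-)\le\int_{D_4}(a^++a^-)\le C(b+\Lambda).
\]
As $\eta^{1+s}b\le Cb^{1+\gamma}$, this proves \eqref{gap}.

Now take $R=1$. The functions $f^\pm$ are unchanged on $D_2$, so \eqref{aa} and
\eqref{gap} give $\int_{D_{1/4}}a^+\le C\omega$. Insert this in \eqref{weak}, and
use \eqref{hg} and Lemmas~\ref{lem:lin} and~\ref{lem:excess} once more. The
result is \eqref{almost}.
\end{proof}

\subsection{Comparison with the linear equation}

From now on $R=1$, so $f^+$ vanishes outside $D_2$.

\begin{lemma}\label{lem:harm}
There is a function $v$ with $\|v\|_{C^2(D_{1/16})}\le Cb$ and
$\|f^+-v\|_{L^1(D_{1/16})}\le C\omega$.
\end{lemma}

\begin{proof}
Since $1+s\ne n$, a suitable multiple $\Phi$ of $|z|^{1+s-n}$ is a fundamental
solution of $L$: we have $L(\Phi*\psi)=\psi$ for $\psi\in C_c^\infty(\R^n)$. See
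\cite{Buc}, which includes the case $n=1$. Fix
$\phi_0\in C_c^\infty(D_{1/4})$ with $\phi_0=1$ on $D_{1/8}$. For
$\psi\in C_c^\infty(D_{1/16})$ put $\phi:=\phi_0\cdot(\Phi*\psi)$. Both $\Phi$
and $\nabla\Phi$ are locally integrable, so
$\|\nabla\phi\|_\infty\le C\|\psi\|_\infty$. Also
\[
L\phi(\xi)=\psi(\xi)-\int T(\xi,z)\psi(z)\,dz,\qquad
T(\cdot,z):=L\big[(1-\phi_0)\,\Phi(\cdot-z)\big].
\]
For $|z|\le1/16$, the function in brackets and its $z$-derivatives are smooth and
grow at most like $|\xi|^s$. Thus $T$ and its first two $z$-derivatives are
bounded on $D_2\times D_{1/16}$. Define
\[
v(z):=\int f^+(\xi)T(\xi,z)\,d\xi+\big(\Phi*(\phi_0g_0)\big)(z).
\]
Then $\|v\|_{C^2(D_{1/16})}\le C(\|f^+\|_{L^1}+\|g_0\|_{C^2})\le Cb$. By
construction,
\[
\int(f^+-v)\psi=\int f^+L\phi-\int g_0\phi .
\]
By \eqref{almost}, this is at most $C\omega\|\psi\|_\infty$ in absolute value.
Take the supremum over $\psi$.
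\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $q$ be the first order Taylor polynomial of $v$ at $0$, and put
$\Pi':=\{t<q(\xi)\}$. Then $|q(\xi)|\le Cb(1+|\xi|)$ and
$|\nu_{\Pi'}-\nu_\Pi|\le Cb$.

Over $\xi\in D_{1/16}$, the slice of $(E\triangle\Pi')\cap Z_2$ has length at
most $|f^+-q|+(f^+-f^-)$. By Lemma~\ref{lem:harm} and \eqref{gap},
\[
|(E\triangle\Pi')\cap B(x_0,r)|\le C(br^{N+1}+\omega)\qquad\text{for }r\le1/16 .
\]
Integrating by parts in the radius, we find
\[
\int_{(E\triangle\Pi')\cap B(x_0,1/16)}\frac{dy}{(\theta+|y-x_0|)^{N+s}}
\le C(b+\omega)+C\int_0^{1/16}\frac{br^{N+1}+\omega}{(\theta+r)^{N+s+1}}\,dr
\le Cb+C\theta^{-N-s}\omega .
\]
Outside $B(x_0,1/16)$ the weight is at most $C(1+|y-x_0|)^{-N-s}$. Its integral
over $U$ is at most $Cb$. Its integral over $\Pi\triangle\Pi'$ is at most
$Cb\int(1+|\xi|)^{-n-s}\,d\xi\le Cb$. Multiplication by $\theta^s$ finishes the
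proof.
\end{proof}

\section{Oscillation of the normal and the critical exponent}\label{sec:6}

\subsection{Iteration over the scales}

\begin{proposition}\label{prop:iter}
For each $\alpha\in[0,s)$ there are $b_1,C_3>0$, depending only on $n,s,\alpha$,
with the following property. Let $p\ge n/s$, $E\in\A(B(x,50r))$, $x\in\Sigma$ and
$0<\mu\le b_1$. Suppose that
\[
\beta(x,r,\Pi)\le\mu,\qquad
\Lambda(x,50\varrho)\le\mu_\varrho:=\mu\,(\varrho/r)^\alpha
\quad\text{for all }\varrho\in(0,r].
\]
Then for each $\varrho\in(0,r]$ there is a half-space $\Pi_\varrho(x)$ with
\begin{equation}\label{it1}
\beta(x,\varrho,\Pi_\varrho(x))\le C_3\mu_\varrho\le b_0 ,
\end{equation}
and $\Pi_r(x)=\Pi$. If $\alpha>0$, there is also a unit vector $\nu(x)$ such that
\begin{gather}
|\nu_{\Pi_\varrho(x)}-\nu(x)|\le C_3\mu_\varrho,\label{it2}\\
|(y-x)\cdot\nu(x)|\le C_3\,\mu_\varrho^{1/N}|y-x|
\quad\text{for }y\in\Sigma\text{ with }|y-x|=2\varrho\le2r.\label{it3}
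\end{gather}
\end{proposition}

\begin{proof}
Fix $\theta\in(0,1)$ with $C_1\theta^s\le\theta^\alpha/4$, and set
$M:=2C_1\theta^{-N-\alpha}$. Take $b_1\le\eps_0$ so small that $Mb_1\le b_0$ and
$C_1\theta^{-N}(Mb_1)^\gamma\le\theta^\alpha/4$.

Start with $\Pi_0=\Pi$, and suppose that
$\beta(x,\theta^jr,\Pi_j)\le b:=M\mu\theta^{j\alpha}$.
Proposition~\ref{prop:decay}, rescaled, gives $\Pi_{j+1}$ with
$|\nu_{\Pi_{j+1}}-\nu_{\Pi_j}|\le C_1b$ and
\[
\beta(x,\theta^{j+1}r,\Pi_{j+1})
\le\tfrac12\theta^\alpha b+C_1\theta^{-N}\mu\theta^{j\alpha}
=M\mu\theta^{(j+1)\alpha}.
\]
Put $\Pi_\varrho(x):=\Pi_j$ for $\theta^{j+1}r<\varrho\le\theta^jr$. Then
\eqref{it1} follows from \eqref{beta}, after a further decrease of $b_1$.

If $\alpha>0$, the normals converge geometrically, which gives \eqref{it2}. By
Lemma~\ref{lem:proj}(i) at scale $\varrho$, both $x$ and $y$ lie within
$C\mu_\varrho^{1/N}\varrho$ of $\partial\Pi_\varrho(x)$. Together with
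\eqref{it2} this gives \eqref{it3}.
\end{proof}

Assume now \eqref{small} with $p\ge n/s$ and $\eps$ small. Let $\Pi=\{t<0\}$ and
$r:=\eps^{1/(N+s)}\le1/200$. For $x\in\Sigma\cap B_{3/4}$ and $\varrho\le r$ we
have
\begin{equation}\label{start}
\beta(x,r,\Pi)\le r^{-N}\eps+Cr^s=:\mu,\qquad
\Lambda(x,50\varrho)\le(50\varrho)^{s-n/p}\eps\le\mu\,(\varrho/r)^{s-n/p}.
\end{equation}
Here $\mu=(1+C)r^s$ tends to zero with $\eps$. So Proposition~\ref{prop:iter}
applies at all these points, with $\alpha=s-n/p$.

\subsection{Exponents above $n/s$}

In this subsection the constants may depend on $p$.

\begin{proof}[Proof of Theorem~\ref{thm:allard}]
Let $x,y\in\Sigma\cap B_{3/4}$. Lemma~\ref{lem:proj}(i) at scale $r$ and
\eqref{it2} give
\begin{equation}\label{first}
|x_N|\le C_2\mu^{1/N}r\le r/100,\qquad|\nu(x)-e_N|\le C\mu .
\end{equation}
It follows that $|y_N-x_N|\le C\mu^{1/N}|y-x|$. Indeed, use \eqref{it3} if
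$|y-x|\le r$, and the height bound otherwise. Hence $\Sigma\cap Z_{1/2}$ is a
Lipschitz graph over its projection.

The sets $Z_{1/2}\cap\{t>r\}$ and $Z_{1/2}\cap\{t<-r\}$ are connected and miss
$\Sigma$. By \eqref{small}, the first misses $E$ and the second lies in $E$. So
the projection is all of $D_{1/2}$, and $E\cap Z_{1/2}$ is the subgraph of the
graph function $u$. By \eqref{it3}, $u$ is differentiable everywhere, with unit
normal $\nu$.

To estimate the oscillation of $\nu$, we use an elementary fact about
half-spaces:
\[
|\nu_{\Pi'}-\nu_{\Pi''}|\le C\varrho^{-N}|(\Pi'\triangle\Pi'')\cap B(x,\varrho)|
\qquad\text{if }\dist(x,\partial\Pi')\le\varrho/2 .
\]
If $\varrho=|x-y|\le r$, apply it to $\Pi_\varrho(x)$ and $\Pi_\varrho(y)$. By
\eqref{beta}, \eqref{it1} and \eqref{it2},
\[
|\nu(x)-\nu(y)|\le C\mu r^{-\alpha}|x-y|^\alpha .
\]
For $|x-y|>r$ the same bound follows from \eqref{first}. Finally,
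$\mu r^{-\alpha}=Cr^{n/p}$. Together with \eqref{first}, this gives
$\|u\|_{C^{1,\alpha}(D_{1/2})}\le Cr^{n/p}$, as claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
We have $\Lambda(x,r)\to0$ as $r\to0$. By Theorem~\ref{thm:density}, no point of
$\Sigma$ has density $0$ or $1$ for $E$. Hence
$\Hn(\Sigma\setminus\partial^*E)=0$. At a point of $\partial^*E$, a small ball
satisfies \eqref{small} after a similarity, so Theorem~\ref{thm:allard} applies.
The set of regular points is relatively open.
\end{proof}

\begin{remark}[Convex sets]\label{rem:convex}
Let $E$ be smooth and convex, and let $\Pi_y\supset E$ be the supporting
half-space at $y\in\Sigma$. Then
\[
H(y)=2\int_{\Pi_y\setminus E}K(y-z)\,dz\ge2r^{-s}\beta(y,r,\Pi_y).
\]
If $x\in\Sigma$ and $r\le R_0$, the area bound in \eqref{density} provides
$y\in\Sigma\cap B(x,r)$ with $r^s|H(y)|\le C\Lambda(x,r)$. Theorem~\ref{thm:allard}
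therefore applies in $B(y,4r)$ once $r^\alpha W^{1/p}$ is small. This recovers the
theorem of \cite{BGSS} quoted in the introduction.
\end{remark}

\subsection{The exponent $n/s$}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We take $r_0:=r$ from \eqref{start}, with $\eps$ to be chosen small.
Proposition~\ref{prop:iter} with $\alpha=0$ gives
$\beta(x,\varrho,\Pi_\varrho(x))\le C\mu$ for all $x\in\Sigma\cap B_{3/4}$ and
$\varrho\le r$. Put $P:=\partial\Pi_\varrho(x)$. Lemma~\ref{lem:proj}(i) yields
(i). It also shows that the projection of $\Sigma\cap B(x,\varrho)$ onto $P$
contains a disc of radius $(1-C\mu^{1/N})\varrho$. This is the lower bound in
(iii).

\medskip\noindent\textbf{Step 1 (good and bad points).}
Suppose $B(x,\varrho)\subset B_{3/4}$. Call $y\in\Sigma\cap B(x,\varrho)$
\emph{good} if
\[
\Lambda(y,50\rho)\le\mu\,(\rho/\varrho)^{s/2}\qquad\text{for all }\rho\le\varrho .
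\]
By \eqref{beta}, $\beta(y,\varrho,\Pi_\varrho(x))\le C\mu$. So at a good point we
may apply Proposition~\ref{prop:iter} with $\alpha=s/2$, with $C\mu$ in place of
$\mu$, and with initial half-space $\Pi_\varrho(x)$. By \eqref{it2} and
\eqref{it3}, any two good points $y,z$ satisfy
\[
|(z-y)\cdot\nu_{\Pi_\varrho(x)}|\le C\mu^{1/N}|z-y| .
\]
Hence the good points lie on a $C\mu^{1/N}$-Lipschitz graph $\Gamma$ over $P$,
and
\begin{equation}\label{Gamma}
\Hn(\Gamma\cap B(x,\varrho))\le(1+C\mu^{1/N})|D_\varrho|\le2|D_\varrho| .
\end{equation}
Each bad point $y$ has a radius $\rho\le\varrho$ with
$\W_p(E,B(y,50\rho))>\mu^p(\rho/\varrho)^{n/2}$. Vitali's lemma selects disjoint
balls $B(y_i,50\rho_i)$ of this kind such that the balls $B(y_i,250\rho_i)$ cover
the bad points. Since the total energy is at most $\eps^p$,
\[
\sum_i(250\rho_i)^n\le\lambda\varrho^n,\qquad\lambda:=250^n(\eps/\mu)^p .
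\]
As $\eps/\mu\le r^N$, the number $\lambda$ tends to zero with $\eps$. We require
$\lambda\le2^{-n}$.

\medskip\noindent\textbf{Step 2 (repetition).}
Start with $x\in\Sigma\cap B_{1/2}$, repeat Step~1 in each ball
$B(y_i,250\rho_i)$, and continue in the same way. The radii are at least halved
each time, so all balls stay in $B(x,2\varrho)\subset B_{3/4}$. In generation $k$
the $n$-th powers of the radii sum to at most $\lambda^k\varrho^n$. Thus the
points covered by every generation form an $\Hn$-null set. Every other point of
$\Sigma\cap B(x,\varrho)$ is good in one of the balls. By \eqref{Gamma},
\[
\Hn(\Sigma\cap B(x,\varrho)\setminus\Gamma)\le2|D_\varrho|\sum_{k\ge1}\lambda^k
\le4\lambda|D_\varrho| .
\]
For small $\eps$ this proves (ii). With \eqref{Gamma} it also proves the upper
bound in (iii).
\end{proof}

\section{Sequences with bounded energy and area}\label{sec:7}

For a bounded set $E$ of finite perimeter and $V\in C_c^\infty(\R^N,\R^N)$, the
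first variation of the fractional perimeter is
\[
P'(E)[V]:=\frac12\iint|\chi_E(x)-\chi_E(y)|\,\mathcal K_V(x,y)\,dx\,dy,
\]
where
\[
\mathcal K_V(x,y):=\big(\Div V(x)+\Div V(y)\big)K(x-y)
+\big(V(x)-V(y)\big)\cdot\nabla K(x-y).
\]
We have $|\mathcal K_V|\le C\|\nabla V\|_\infty K(x-y)$. Also,
$\int|\chi_E(x+z)-\chi_E(x)|\,dx$ is at most $|z|$ times the perimeter of $E$.
So the integral converges absolutely, and the region $|x-y|<\delta$ contributes
at most $C\delta^{1-s}\|\nabla V\|_\infty$ times the perimeter.

Let $\nu$ be the outer normal of $E$ and let $S$ be closed. We call $H$ the
\emph{weak curvature} of $E$ outside $S$ if
\begin{equation}\label{weakH}
P'(E)[V]=\int_{\partial^*E}H\,V\cdot\nu\,d\Hn
\qquad\text{for all }V\in C_c^\infty(\R^N\setminus S,\R^N).
\end{equation}

\begin{lemma}\label{lem:var}
Every bounded $E\in\A(\R^N)$ satisfies \eqref{weakH} with $S=\emptyset$.
\end{lemma}

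\begin{proof}
Let $\phi$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on
$[1,\infty)$. Put $K^\delta(z):=K(z)\phi(|z|/\delta)$ and
\[
u_\delta:=K^\delta*(1-2\chi_E)=\int_0^1\phi'(t)H_{\delta t}\,dt .
\]
Then $u_\delta$ is smooth, and $u_\delta\to H$ in $L^1(\Sigma)$. We have
\[
|\chi_E(x)-\chi_E(y)|=\chi_E(x)(1-2\chi_E(y))+\chi_E(y).
\]
Using this and symmetry, we see that $P'(E)[V]$, formed with $K^\delta$ in place
of $K$, equals
\[
\int_E\Div(u_\delta V)\,dx=\int_{\partial^*E}u_\delta\,V\cdot\nu\,d\Hn .
\]
Let $\delta\to0$, using dominated convergence in the double integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
\textbf{Step 1 (the limit).}
By Corollary~\ref{cor:diam}, all $E_j$ lie in one ball. By compactness in $BV$
and Blaschke's selection theorem, a subsequence satisfies $E_j\to E$ in measure
and $\Sigma_j\to\Sigma$ in Hausdorff distance. Here $E$ has finite perimeter.

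The two volume bounds in \eqref{density} pass to the limit at every point of
$\Sigma$. Hence $|\Sigma|=0$. On each component of $\R^N\setminus\Sigma$,
$\chi_E$ is almost everywhere constant. We may thus take $E$ to be a union of such
components, and then $\partial E=\Sigma$. The set $S:=\Sigma\setminus\partial^*E$
is $\Hn$-null. So $\Hn(\Sigma)$ is the perimeter of $E$, which is at most
$\liminf\Hn(\Sigma_j)$.

\medskip\noindent\textbf{Step 2 (graphs).}
Let $x\in\partial^*E$, with tangent half-space $\Pi$. Choose $\varrho$ so small
that
\[
\varrho^{s-n/p}W^{1/p}\le\eps_*,\qquad
|(E\triangle\Pi)\cap B(x,\varrho)|<\eps_*\varrho^N .
\]
The second inequality also holds for $E_j$ when $j$ is large. By
Theorem~\ref{thm:allard}, in a fixed cylinder about $x$ the $\Sigma_j$ are single
graphs, bounded in $C^{1,s-n/p}$. They converge in $C^1$, by the
Arzel\`a--Ascoli theorem and uniqueness of the limit. So $\Sigma$ is a
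$C^{1,s-n/p}$ graph there, with $E$ on one side. In particular $S$ is closed.

\medskip\noindent\textbf{Step 3 (the energy).}
Let $V\in C_c^\infty(\R^N\setminus S,\R^N)$. The bound on the region
$|x-y|<\delta$ is uniform in $j$, so $P'(E_j)[V]\to P'(E)[V]$. Let $p'=p/(p-1)$.
By Step~2 and a partition of unity,
\[
\|V\cdot\nu_j\|_{L^{p'}(\Sigma_j)}\to\|V\cdot\nu\|_{L^{p'}(\Sigma)} .
\]
Lemma~\ref{lem:var} and H\"older's inequality give
\[
|P'(E)[V]|\le\liminf_{j\to\infty}\W_p(E_j)^{1/p}\,
\|V\cdot\nu\|_{L^{p'}(\Sigma)} .
\]
The Hahn--Banach and Riesz theorems now provide $H\in L^p(\Sigma\setminus S)$
satisfying \eqref{weakH}, with the asserted bound.
\end{proof}

\appendix
\section{Sharpness of the hypotheses}\label{app}

\begin{example}[The range of $p$]
Let $p<n/s$ and $E=\{t<0\}\cup B(e_N/4,\varrho)$ with $\varrho$ small. We have
$|H|\le C\varrho^N$ on the plane and $|H|\le C\varrho^{-s}$ on the sphere. So
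$\W_p(E,B_1)\to0$ as $\varrho\to0$, and \eqref{small} holds for any given
$\eps$. Yet $\Sigma\cap Z_{1/2}$ is not a graph. Also, \eqref{density} fails for
$x$ on the sphere and $r=1/8$.
\end{example}

\begin{example}[Flatness]
The sets $\{x_1x_2>0\}$ and $\{\sin(jx_N)>0\}$, $j\in\mathbb N$, are admissible.
Reflection in any of their boundary hyperplanes exchanges the two sides, so
$H\equiv0$. The first is singular, and the others have arbitrarily large area in
$B_1$. Thus small energy alone gives neither regularity nor a local upper bound
for the area.
\end{example}

\begin{example}[The H\"older exponent]
Let $s-n/p<\alpha'<s$. Let $E$ be the subgraph of
$u(\xi)=\eps\phi(\xi)|\xi|^{1+\alpha'}$, where $\phi\in C_c^\infty(\R^n)$ equals
$1$ near $0$. This set is admissible by Example~\ref{ex:sing}. Comparison with
the tangent half-space gives, for $|\xi|\le1$ and with constants depending on
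$\phi$ and $\alpha'$,
\[
|H(\xi,u(\xi))|
\le C\eps\int\frac{\min\{|\xi|^{\alpha'-1}d^2,\,d^{1+\alpha'}\}}{d^{N+s}}\,d\zeta
\le C\eps|\xi|^{\alpha'-s}.
\]
The right side lies in $L^p(D_1)$, so \eqref{small} holds with a constant
multiple of $\eps$. But $\nabla u$ is not H\"older continuous with any exponent
larger than $\alpha'$. Hence the exponent $s-n/p$ in Theorem~\ref{thm:allard}
cannot be increased.
\end{example}

\end{document}
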